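\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage[T1,T5]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand\labelenumi{(\roman{enumi})}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\A}{\mathscr{A}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hbar}{\overline{\mathcal{H}}}

\title[The generalized spherical class conjectures]{The Lannes--Zarati homomorphism and the generalized spherical class conjectures}
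\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an unstable module over the mod $2$ Steenrod algebra. Hưng and Powell proved that, in positive stems and homological degree $s\geq 3$, the Lannes--Zarati homomorphism of $M$ is zero on the image of the algebraic transfer. We show that it is zero on the whole Ext group when $s\geq 4$, and also when $s=3$ and $M$ is an unstable algebra. It is non-zero for $s=3$ and $M=F(1)$. Thus the generalized algebraic spherical class conjecture fails for $s=3$ and holds for every larger $s$.

We also prove the topological conjecture for every connected space $X$: the mod $2$ Hurewicz map of $QX$ kills all classes of Adams filtration at least three.
\end{abstract}

\maketitle

\section{Introduction}

For a pointed space $X$, put $QX=\Omega^\infty\Sigma^\infty X$ and consider the mod $2$ Hurewicz map
\[
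h:\pi_*(Q_0X)\longrightarrow H_*(Q_0X;\F)
\]
in positive degrees. Curtis \cite{Curtis} predicted that, for $X=S^0$, only classes of Hopf or Kervaire invariant one contribute to its image. Hưng extended the prediction to all spaces.

\begin{conj}[{\cite[Conjecture 1.1]{HT}}]\label{conj:top}
For every pointed CW-complex $X$, the map $h$ kills the classes of Adams filtration at least $3$.
\end{conj}

Let $\A$ be the Steenrod algebra and $R_sM$ the Singer construction on an unstable $\A$-module $M$. Lannes and Zarati \cite{LZ} defined a natural map
\[
\varphi_s:R_sM\longrightarrow \Tor^\A_s(\F,\Sigma^{-s}M).
\]
Its dual is the Lannes--Zarati homomorphism, an algebraic model for $h$ in which the degree in $R_sM$ is the stem.

\begin{conj}[{\cite[Conjecture 1.2]{HT}}]\label{conj:alg}
For every unstable module $M$ and every $s\geq 3$, the map $\varphi_s$ is zero in positive degrees.
\end{conj}

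The main theorem of Hưng and Powell \cite{HPo} is the weak form of Conjecture \ref{conj:alg}, in which $\varphi_s$ is composed with the dual of Singer's transfer. The conjecture itself was known for $M=\F$ and $s\leq 5$ \cite{H97,H03,HQT}, for projective spaces in low homological degrees \cite{HT}, and on certain decomposable elements \cite{HPe,Tuan}. A recent preprint of OpenAI \cite{OAI} proves Curtis's conjecture, and with it Conjecture \ref{conj:top} for spheres.

Our first result decides Conjecture \ref{conj:alg} for every $s$. In an unstable module, $x^2$ means $Sq^{|x|}x$. Classes in Tor are written in the bar complex.

\begin{Theorem}\label{thm:alg}
Let $M$ be an unstable module.
\begin{enumerate}
\item If $s\geq4$, then $\varphi_s$ is zero in positive degrees.
\item In positive degrees, the image of $\varphi_3$ is spanned by the classes
\[
[Sq^1|Sq^1|Sq^1]\,x^8,\qquad x\in M\text{ of odd degree}.
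\]
They vanish if $M$ is an unstable algebra, with or without unit.
\item For the free unstable module $M=F(1)$, the map $\varphi_3$ is non-zero in degree $8$.
\end{enumerate}
\end{Theorem}

In particular, Conjecture \ref{conj:alg} holds for all $s\geq 3$ when $M$ is the cohomology of a space. This includes the classical case $M=\F$. Conjecture \ref{conj:top} does not follow formally, because the Hurewicz image of a class may lie deeper than its Adams filtration predicts. It is our second result.

\begin{Theorem}\label{thm:top}
If $X$ is a connected pointed CW-complex and $\alpha\in\pi_*(QX)$ has Adams filtration at least $3$, then $h(\alpha)=0$.
\end{Theorem}

\begin{rem}\
\begin{enumerate}
\item Theorem \ref{thm:alg} implies the main theorem of \cite{HPo}. Indeed, the dual transfer sends the class in (ii) to that of $1\otimes x^8=Sq^{4|x|}(1\otimes x^4)$, which is $\A$-decomposable.
\item Stably, any $X$ is a wedge of a connected complex and copies of $S^0$. Hence Theorem \ref{thm:top} and the case $X=S^0$ from \cite{OAI} together give Conjecture \ref{conj:top} in full. The proofs below do not use \cite{OAI}.
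\item We do not determine the odd degrees $|x|>1$ in which the class in (ii) can be non-zero for a general module.
\end{enumerate}
\end{rem}

Both proofs follow the same plan.
\begin{enumerate}
\item Suspend until the class in question becomes a square.
\item Use a James--Hopf map, or its algebraic analogue, to turn the square into an extension of modules.
\item Show that such an extension forces the class to be a higher power, and then study these powers directly.
\end{enumerate}
The first two steps are close to the strategy of \cite{OAI} for spheres, where an obstruction to extensions is proved for ideals in Dickson algebras. Spherical squares were studied earlier by Eccles and Zare (see \cite{Zare}). Here the obstruction is Proposition \ref{prop:core}, which applies to every unstable module. The last step of Theorem \ref{thm:top} is modelled on the secondary operations that Brown and Peterson \cite{BP} used for the Kervaire invariant.

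\bigskip\noindent
{\bf Organization of the paper:} Section \ref{s:back} fixes notation and Section \ref{s:red} lowers the homological degree. Section \ref{s:St} evaluates $\varphi_s$ on total Steenrod powers and gives the counterexample. The two theorems are proved in Sections \ref{s:alg} and \ref{s:top}. The Appendix contains a lemma on Adams filtration.

\section{Background}\label{s:back}

Write $\nu$ for the $2$-adic valuation and $\Phi$ for the doubling functor. Put $Sq=\sum_i Sq^i$ and $Sq_jx=Sq^{|x|-j}x$. A \emph{form of degree $m$} on an $\A$-module is an $\A$-linear map to $\Sigma^m\F$. We abbreviate $\Tor_s^\A(\F,N)$ to $\Tor_s(N)$ and ignore suspensions inside Tor. In bar degree one, $[\theta\theta']y$ and $[\theta]\theta'y$ differ by a boundary whenever $\theta,\theta'$ have positive degree.

Let $P_s$ be the polynomial algebra on $s$ classes of degree one. The Dickson algebra is $D_s=P_s^{GL_s}=\F[c_0,\dots,c_{s-1}]$, where
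\[
f(t)=\prod_{v\in P_s^1}(t+v)=\sum_{i=0}^s c_it^{2^i}.
\]
We write $c_{s,i}$ when the rank matters, and put $w=f(1)$. For an unstable module $M$, let $\St_1x=\sum_ju^j\otimes Sq_jx\in P_1\otimes M$ and $\St_s=\St_1\St_{s-1}$. The map $\St_s$ is additive, multiplicative and $GL_s$-invariant. The module $R_sM\subset P_s\otimes M$ is the free $D_s$-module on $\St_sM$. The following formulae are standard (see \cite{LZ,Powell}):
\begin{gather}
\sum_jt^jSq_j\St_sx=\sum_jf(t)^j\,\St_s(Sq_jx),\qquad
Sq\,\St_sx=\sum_iw^{|x|-i}\,\St_s(Sq^ix),\label{e:St}\\
Sq\,c_0=wc_0,\qquad Sq\,c_1=w(c_0+c_1)+c_0^2,\label{e:c}\\
R_s\Sigma M=\Sigma\, c_0R_sM.\label{e:susp}
\end{gather}

There is an inclusion $R_sM\subset R_1R_{s-1}M=R_1D_{s-1}\cdot\St_sM$. If $u$ is the variable of the outer $R_1$, then $c_{s,0}=u\,\St_1(c_{s-1,0})$. The larger module is fixed by the stabilizer of $u$ in $GL_s$. Summing over its $2^s-1$ cosets defines
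\[
\Tr:R_1R_{s-1}M\longrightarrow R_sM.
\]

\begin{lem}\label{l:Tr}
The map $\Tr$ is an $\A$-linear and $D_s$-linear retraction. It sends $uR_1R_{s-1}M$ into $c_0R_sM$, and $\Tr(u^{2^s-1})=c_0$.
\end{lem}

\begin{proof}
The first assertion holds because the index is odd. The cosets correspond to the non-zero linear forms $v$. For $v\ne u$, those of $v$ and $v+u$ are related by a transvection that is the identity modulo $u$. Hence $\Tr(p)\equiv p \pmod u$ for $p\in R_1D_{s-1}$. An invariant divisible by $u$ is divisible by $c_0$, which gives the second assertion. For the third, compare the coefficients of $t^{-2^s}$ in $\sum_v(t+v)^{-1}=c_0/f(t)$.
\end{proof}

Let $\D$ be destabilization and $\D_s$ its left derived functors. We use the following form of the results of Singer and of Lannes and Zarati.

\begin{thm}[see \cite{Powell}]\label{t:cx}
The functors $R_s$ extend to exact functors on all $\A$-modules $N$, with $R_sN\subset R_{s-1}R_1N$. The map
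\[
\partial:R_1N\to\Sigma^{-1}N,\qquad u^a\St_1x\mapsto \Sigma^{-1}Sq^{|x|+a+1}x,
\]
is $\A$-linear. The maps $R_{s-1}\partial$ make $\C_sN=\Sigma R_s\Sigma^{s-1}N$ a natural chain complex with $H_s\C N\cong\D_sN$.
\end{thm}

Since $\partial$ vanishes on unstable modules, $\D_s(\Sigma^{1-s}M)=\Sigma R_sM$ for unstable $M$. The map $\varphi_s$ is obtained by deriving $\D N\to\F\otimes_\A N$. It kills $\A$-decomposables. Under \eqref{e:susp}, the map $\varphi_s$ for $\Sigma M$ is the restriction of the one for $M$.

\section{Reduction arguments}\label{s:red}

Let $\Omega$ be the left adjoint of suspension on unstable modules, so that $\Omega\D=\D\Sigma^{-1}$. Every complex $C$ of projective unstable modules gives a short exact sequence
\begin{equation}\label{e:EHP}
0\to\Phi C\to C\to\Sigma\Omega C\to0.
\end{equation}
Let $G\to M$ be a free resolution of an unstable module and take $C=\D(\Sigma^{2-s}G)$. Then $H_sC=\Sigma R_s\Sigma M$, and $H_{s-1}C=\Sigma R_{s-1}M$ is a suspension. The long exact sequence therefore yields the natural exact sequence of \cite{LZ}:
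\begin{equation}\label{e:pi}
0\to c_0R_sM\to R_sM\xrightarrow{\ \pi\ }\Phi R_{s-1}M\to0.
\end{equation}
We have $\pi(\St_sx)=\Phi\St_{s-1}x$. Indeed, when $x$ is the generator of $F(n)$, these are the only non-zero elements in their degree.

\begin{prop}\label{p:red}
Let $z:\Tor_s(M)\to\F$ be linear. Suppose that $z\varphi_s$ is a form of positive degree that factors through $\pi^p:R_sM\to\Phi^pR_{s-p}M$, and let $\phi_p$ be the resulting form on $R_{s-p}M$. Then there is a linear map $z_p:\Tor_p(R_{s-p}M)\to\F$ such that
\[
\phi_p(y)=z_p\varphi_p(\St_py)\qquad\text{for } y\in R_{s-p}M.
\]
\end{prop}

\begin{proof}
Put $q=s-p$ and choose a free resolution $G'\to R_qM$. The total complex of $\C(\Sigma^{1-q}G)$ maps by quasi-isomorphisms to both $\C(\Sigma^{1-q}M)$ and $\D(\Sigma^{1-q}G)$. The differential of $\C(\Sigma^{1-q}M)$ vanishes on its term $\Sigma R_qM$ of degree $q$. By projectivity, there is a chain map $\Sigma G'[q]\to\D(\Sigma^{1-q}G)$ inducing the identity on $H_q$. Its target is unstable, so it factors through a map
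\[
g:\D(\Sigma G')[q]\longrightarrow\D(\Sigma^{1-q}G).
\]
In homological degree $s$, the map $\Omega^pg$ induces $\mu:R_pR_qM\to R_sM$. Likewise, $\F\otimes_\A\Omega^pg$ induces a map $j:\Tor_p(R_qM)\to\Tor_s(M)$ in the degrees under consideration, and $\varphi_s\mu=j\varphi_p$. Naturality of \eqref{e:EHP}, applied to $g,\Omega g,\dots,\Omega^{p-1}g$, gives $\pi^p\mu=\pi^p$. Thus $\pi^p\mu(\St_py)=\Phi^py$, and we may take $z_p=zj$.
\end{proof}

\section{The image of $\St_s$}\label{s:St}

\begin{prop}\label{p:tower}
Let $x\in M$ have degree $n>0$. Then $\varphi_1(\St_1x)=[Sq^{n+1}]x$ and, for $s\geq2$,
\[
\varphi_s(\St_sx)=[Sq^1|\cdots|Sq^1]\,x^{2^s}.
\]
In particular, the latter class is zero if $x^{2^s}\in Sq^1M$.
\end{prop}

\begin{proof}
Put $a_i=Sq^{2^in+1}$ and $b_i=Sq^{2^in}$. The Adem relations give $a_{i+1}a_i=0$ and $b_{i+1}a_i=a_{i+1}b_i$. In the bar resolution of $M$, the elements $x_i=1[a_{i-1}|\cdots|a_0]x$ satisfy $dx_{i+1}=a_ix_i$. Since $\Sigma^{-i}x_i$ has degree $2^in$, the differential of $\C$ sends $\St_{s-i}(\Sigma^{-i}x_i)$ to $\St_{s-i-1}(\Sigma^{-i-1}a_ix_i)$. This zigzag shows that
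\[
\varphi_s(\St_sx)=[a_{s-1}|\cdots|a_0]x.
\]

Suppose that $2^{s-1}n$ is even, so that $Sq^1b_{s-1}=a_{s-1}$ and $Sq^1a_{s-1}=0$. Let $\sigma_t$ denote a string of $t\geq 0$ copies of $Sq^1$. The boundary of
\[
\sum_{i=0}^{s-1}[\sigma_{t+1}|a_{s-1}|\cdots|a_{i+1}|b_i|a_{i-1}|\cdots|a_0]x
\]
telescopes to $[\sigma_t|a_{s-1}|\cdots|a_0]x+[\sigma_{t+1}|a_{s-1}|\cdots|a_1]x^2$. Applying this $s$ times gives the formula. Finally, $[\sigma_s]Sq^1b$ is the boundary of $[\sigma_{s+1}]b$.
\end{proof}

\begin{cor}\label{c:F1}
If $x$ generates $F(1)$, then $\varphi_3(\St_3x)\neq0$.
\end{cor}

\begin{proof}
The module $F(1)$ has basis $\{x^{2^i}\}$. Let $L$ be its submodule of elements of degree at least $8$. The class $[Sq^1|Sq^1|Sq^1]x^8$ is non-zero in $\Tor_3(L)$, in internal degree $11$. The quotient $F(1)/L$ is concentrated in degrees $1,2,4$, and $\mathrm{Ext}^4_\A(\F,\F)$ vanishes in stems $6,5,3$. Hence $\Tor_4(F(1)/L)$ is zero in internal degree $11$, and the class remains non-zero in $\Tor_3(F(1))$.
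\end{proof}

For classes of even degree we use the Adem relation
\begin{equation}\label{e:adem}
Sq^{m+1}=Sq^4Sq^{m-3}+Sq^mSq^1+Sq^{m-1}Sq^2\qquad(8\mid m,\ m>0).
\end{equation}

\begin{lem}\label{l:c3}
Let $s\geq2$, and let $a\in M$ satisfy $|a|\equiv1\pmod4$ and $Sq^1a=0$. Then $[Sq^4]\,c_0^3\St_sa$ is a boundary in the bar complex of $c_0R_sM$.
\end{lem}

\begin{proof}
Put $Z=c_0^2\St_sa$ and $b=c_1Z$. Modulo terms that raise the degree by at least $8$, we have $w^4=1$. To the same precision, \eqref{e:St} and \eqref{e:c} give
\[
Sq\,Z=w^{-1}Z,\qquad Sq\,b=(c_1+c_0+c_0^2w^{-1})Z.
\]
Thus $Sq^1b=c_0Z$ and $Sq^3b=0$. Also $Sq^4b$ is zero for $s>2$, and equals $c_0^2Z=Sq^1(c_0b)$ for $s=2$. Since $Sq^4Sq^1=Sq^1Sq^4+Sq^2Sq^3$, the chain $[Sq^4]Sq^1b$ is homologous to $[Sq^1]Sq^4b$, which is a boundary.
\end{proof}

\begin{cor}\label{c:even}
If $x\in M$ has even degree $n>0$, then $[Sq^{4n+1}]\St_2x=0$ in $\Tor_1(R_2M)$.
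\end{cor}

\begin{proof}
By \eqref{e:St}, the class $y=\St_2x$ is killed by $Sq^1$ and $Sq^2$, and $Sq_3y=c_0^3\St_2(Sq_3x)$. Apply \eqref{e:adem} and Lemma \ref{l:c3} with $a=Sq_3x$.
\end{proof}

\section{Proof of Theorem \ref{thm:alg}}\label{s:alg}

The obstruction comes from two opposite bounds on the exponent of $u$.

\begin{lem}\label{l:key}
Let $N$ be an unstable module with an $\A$-linear action $P_1\otimes N\to N$. Put $k=\nu(m+1)$. If $y\in u^{2^k}N$ has degree $m$, then $[Sq^{m+1}]y=0$ in $\Tor_1(N)$.
\end{lem}

\begin{proof}
By naturality, it suffices to treat an element $u^{2^k}\otimes y'$ of $P_1\otimes N$. Choose an exact sequence $0\to L\to G\to N\to0$ with $G$ free and non-negatively graded, and lift $y'$ to $b\in G$. Then $B=|b|+1$ is divisible by $2^{k+1}$. Since $P_1\otimes G$ is free, $\Tor_1(P_1\otimes N)$ embeds in $\F\otimes_\A(P_1\otimes L)$. The class in question maps to
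\begin{equation}\label{e:class}
Sq^{m+1}(u^{2^k}\otimes b)=u^{2^{k+1}}\otimes Sq^Bb+u^{2^k}\otimes Sq^{B+2^k}b.
\end{equation}

Let $g\in G$ and $C>|g|$, so that $Sq^Cg\in L$. If $2^j\mid C$, the Adem relation has the form
\begin{equation}\label{e:ad2}
Sq^{2^j}Sq^Cg=\binom{C-1}{2^j}Sq^{C+2^j}g+\sum_{0<i\leq2^{j-1}}\epsilon_i\,Sq^{C+2^j-i}Sq^ig .
\end{equation}
The binomial coefficient is $0$ if $\nu(C)=j$ and $1$ if $\nu(C)>j$. In each term of the sum, $C+2^j-i>|Sq^ig|$ and $\nu(C+2^j-i)<j$.

We claim that $u^a\otimes Sq^Cg$ is $\A$-decomposable in $P_1\otimes L$ whenever $a>0$ and $\nu(a)>\nu(C)$. Put $j=\nu(C)$. Then
\[
Sq^{2^j}(u^{a-2^j}\otimes Sq^Cg)=u^a\otimes Sq^Cg+u^{a-2^j}\otimes Sq^{2^j}Sq^Cg.
\]
By \eqref{e:ad2}, the last term is a sum of elements of the same kind with smaller $\nu(C)$. The claim follows by induction on $j$.

Now expand $Sq^{2^k}(u^{2^k}\otimes Sq^Bb)$ using \eqref{e:ad2}. The result is \eqref{e:class} plus elements covered by the claim. Hence \eqref{e:class} is decomposable.
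\end{proof}

\begin{lem}\label{l:low}
Let $N$ be unstable and let $\psi$ be a form of degree $m$ on $R_1N$. If $2^k\mid m+1$, then $\psi(u^a\St_1x)=0$ for all $a<2^k-1$.
\end{lem}

\begin{proof}
Take a counterexample with $a$ minimal. Then $k\geq1$ and $m=a+2|x|$, so $a$ is odd. Write $\nu(a+1)=l+1$, so that $l+1<k$. The equation $2(a+|x|+1)=(m+1)+(a+1)$ gives $\nu(a+|x|+1)=l$. By \eqref{e:St},
\[
Sq^{2^l}(u^{a-2^l}\St_1x)=\binom{a+|x|-2^l}{2^l}u^a\St_1x+(\text{terms with smaller exponent of }u).
\]
The coefficient is $1$, since $a+|x|-2^l\equiv-1\pmod{2^{l+1}}$. Applying $\psi$ gives a contradiction.
\end{proof}

\begin{prop}\label{prop:core}
Let $r\geq2$, let $\psi$ be a non-zero form of degree $m$ on $R_rM$, and put $k=\nu(m+1)$. Suppose that $\psi$ vanishes on $\Tr(u^{2^k}R_1R_{r-1}M)$. Then $m$ is even and $\psi$ vanishes on $c_0R_rM$.
\end{prop}

\begin{proof}
Suppose that $k\geq1$, and let $e$ be maximal with $\psi(c_0^eR_rM)\neq0$. For $y\in R_rM$, Lemma \ref{l:Tr} gives
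\[
c_0^{2^k-1}y=\Tr\big(u^{2^r-1}c_0^{2^k-2}y\big).
\]
The argument of $\Tr$ is divisible by $u^{2^k}$, because $r\geq2$ and $u$ divides $c_0$. Hence $e<2^k-1$.

Write $y=\St_1y'+uy''$ with $y'\in R_{r-1}M$ and $y''\in R_1R_{r-1}M$. Then
\[
\psi(c_0^ey)=\psi\Tr\big(u^e\St_1(c_{r-1,0}^e\,y')\big)+\psi\big(c_0^e\,\Tr(uy'')\big).
\]
The first term vanishes by Lemma \ref{l:low}. The second vanishes by Lemma \ref{l:Tr} and the maximality of $e$. This contradicts the choice of $e$, so $k=0$. The hypothesis now applies to $c_0y=\Tr(c_0y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
Part (iii) is Corollary \ref{c:F1}. Let $s\geq3$ and let $\phi=z\varphi_s$ be a non-zero form of positive degree, where $z:\Tor_s(M)\to\F$ is linear.

Assume first that $\phi(c_0R_sM)=0$. By \eqref{e:pi}, $\phi$ defines a form $\phi_1$ on $R_{s-1}M$, of degree $m$ say. Propositions \ref{p:red} and \ref{p:tower} give
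\begin{equation}\label{e:phi1}
\phi_1(y)=z_1\big([Sq^{m+1}]y\big).
\end{equation}
Apply Lemma \ref{l:key} to $N=R_1R_{s-2}M$ and push forward along $\Tr$. This shows that $\phi_1$ satisfies the hypothesis of Proposition \ref{prop:core}. Hence $\phi$ factors through $\pi^2$, and
\[
\phi_2(y)=z_2\big([Sq^1|Sq^1]y^4\big)\qquad\text{for } y\in R_{s-2}M.
\]
In every positive rank,
\begin{equation}\label{e:fourth}
(c_0y)^4=Sq^1(c_0^3c_1y^4),
\end{equation}
where $c_1=1$ in rank one. Thus $\phi_2$ kills $c_0R_{s-2}M$. So $\phi$ factors through $\pi^3$, and
\begin{equation}\label{e:phi3}
\phi_3(y)=z_3\varphi_3(\St_3y)=z_3\big([Sq^1|Sq^1|Sq^1]y^8\big)\qquad\text{for } y\in R_{s-3}M.
\end{equation}

The assumption is in fact automatic. Let $e$ be maximal with $\phi(c_0^eR_sM)\neq0$. By \eqref{e:susp}, the preceding argument applies to $\Sigma^eM$. If $e>0$, then $R_{s-3}\Sigma^eM$ is a suspension. All squares in it vanish, which contradicts \eqref{e:phi3}.

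Take $s=3$. As $z$ was arbitrary, $\varphi_3$ kills $\ker\pi^3$ in positive degrees. It also kills $\St_3x$ for $|x|>0$ even, by \eqref{e:phi1} and Corollary \ref{c:even}. Since $R_3M=\ker\pi^3\oplus\St_3M$, Proposition \ref{p:tower} gives the description in (ii). In an unstable algebra, an element $x$ of odd degree satisfies $x^8=Sq^1(x^6Sq_1x)$. This completes (ii).

Take $s\geq4$. By \eqref{e:phi3} and the case $s=3$ applied to $R_{s-3}M$, the form $\phi_3$ kills elements of even degree. By \eqref{e:pi}, elements of odd degree lie in $c_0R_{s-3}M$. Their eighth powers are in the image of $Sq^1$ by \eqref{e:fourth}, so $\phi_3$ kills them too. Hence $\phi=0$, a contradiction, and (i) follows.
\end{proof}

\section{Proof of Theorem \ref{thm:top}}\label{s:top}

A non-zero class $h(\alpha)$ remains non-zero after mapping $X$ to a suitable finite product of connected mod $2$ Eilenberg--Mac\,Lane spaces. We may therefore assume that $X$ has finite type. Put $M=\widetilde H^*X$ and $\DD_iX=(X^{\wedge i})_{h\Sigma_i}$. Cohomology of extended powers is reduced.

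\subsection{Recollections}
We use the following facts; for (a)--(c) see \cite{CLM,K82,K83,KM}.

\smallskip
(a) The James--Hopf maps $j_i:QX\to Q\DD_iX$ split $QX$ stably as $\bigvee_i\DD_iX$. The summand $\DD_iX$ has \emph{weight} $i$. The algebra $H_*QX$ is polynomial on Dyer--Lashof monomials, and its product and the homology suspension respect weights. The coproduct does not lower total weight, and the generators are primitive for its weight-preserving part. Consequently the lowest-weight component of a non-zero primitive has weight $2^s$ for some $s$, and is a sum of monomials $Q^Ix$ of length $s$.

\smallskip
(b) Let $V=(\mathbb Z/2)^s$ act on itself. The diagonal gives a map $\Delta_s:BV\times X\to QX$. Transfers from proper subgroups of $V$ vanish, so $\Delta_s^*$ kills every positive weight except $2^s$. In that weight it is a surjection
\[
\rho:H^*\DD_{2^s}X\to R_sM,
\]
dual to the inclusion of the span of the monomials of length $s$. Homology suspension is dual to \eqref{e:susp}.

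The primitives of $H^*QX$ split by weight and occur only in the weights $2^s$. For $s\geq1$, the map $\rho$ identifies those of weight $2^s$ with $c_0R_sM$.

For $\ell=2^{s-1}$, let $\tr:H^*\DD_2\DD_\ell X\to H^*\DD_{2\ell}X$ be the transfer, and let $P(y)$ denote the external square. The only $V$-invariant bisections of $V$ are those into the cosets of a hyperplane. The double coset formula therefore gives
\begin{equation}\label{e:dc}
\rho\,\tr\big(u^aP(y)\big)=\Tr\big(u^a\St_1\rho y\big).
\end{equation}

(c) Sorting pairs of $\ell$-element subsets by the size of their union gives $j_2j_\ell\alpha=\sum_{i\leq2\ell}t_i\,j_i\alpha$. Here the $t_i:\DD_iX\to\DD_2\DD_\ell X$ are stable maps, and $t_{2\ell}$ is the transfer.

\smallskip
(d) Let $\gamma\in\pi_{2m}(QZ)$, with $m\geq2$, be zero in $H_*Z$. The cohomology of its stable mapping cone is an extension of $\widetilde H^*Z$ by $\Sigma^{2m+1}\F$. It defines $\epsilon_\gamma:\Tor_1(\widetilde H^*Z)\to\F$ by $\sum[\theta_i]y_i\mapsto\sum\theta_i\tilde y_i$, where a tilde denotes a lift. For $y\in H^mZ$,
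\[
\epsilon_\gamma\big([Sq^{m+1}]y\big)=\langle P(y),j_2\gamma\rangle .
\]
Indeed, in the universal case $Z=K(\F,m)$, both sides detect the generator of $\pi_{2m}(QZ)=\mathbb Z/2$.

\smallskip
(e) If $\alpha$ has Adams filtration at least $3$, then $h(\alpha)$ vanishes in weights less than $8$ \cite[\S1.3]{K18}. Moreover, $j_2\alpha$ has Adams filtration at least $2$, by Lemma \ref{l:AF}.

\subsection{Reduction to powers of even-dimensional classes}
Suppose that $\alpha\in\pi_d(QX)$ has Adams filtration at least $3$ and that $h(\alpha)\ne0$. The class $h(\alpha)$ is primitive and $\A$-annihilated. By (a), (b) and (e), its lowest-weight component is a form $\phi$ on $R_sM$ with $s\geq3$. After suspending $X$, we may assume that $\phi\neq0$ and $\phi(c_0R_sM)=0$.

\begin{prop}\label{p:pure}
There is a class $x\in M$ of even degree with $\phi(\St_sx)\ne0$.
\end{prop}

\begin{proof}
Put $r=s-1$ and $\ell=2^r$. By Lemma \ref{l:Tr}, the formula $\phi_1(y)=\phi(\Tr\,\St_1y)$ defines a non-zero form on $R_rM$, of degree $m=d/2$. The classes $j_i\alpha$ with $i<2\ell$ are zero in $H_*\DD_iX$. With $\gamma=j_\ell\alpha$, facts (c), (d) and \eqref{e:dc} give
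\begin{equation}\label{e:eps}
\epsilon_\gamma\big([Sq^{m+1}]y\big)=\phi(\Tr\,\St_1\rho y)=\phi_1(\rho y)\qquad\text{for } y\in H^m\DD_\ell X.
\end{equation}
Apply Lemma \ref{l:key} to $N=H^*\DD_2\DD_{\ell/2}X$ and push forward along $\tr$. By \eqref{e:dc}, the form $\phi_1$ satisfies the hypothesis of Proposition \ref{prop:core}. So $m$ is even, and $\phi_1(\rho y)=\epsilon_\gamma([Sq^1]y^2)$.

Call $y$ \emph{negligible} if $y^2$ is the reduction of an integral torsion class. Such an integral class extends over the cone of $\gamma$, so $\phi_1(\rho y)=0$ for negligible $y$. The following classes are negligible:
\begin{itemize}
\item any $y$ of odd degree, since $y^2=Sq^1Sq_1y$;
\item $u^aP(y)$ for $a>0$, since its square is $Sq^1(u^{2a-1}P(y^2))$;
\item $P(y)$ for negligible $y$, since the external square of an integral torsion class of even degree is again integral and torsion;
\item the transfer of a negligible class.
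\end{itemize}
Induction on $r$, using \eqref{e:dc}, shows that $R_rM$ is spanned by images of negligible classes together with the $\St_rx$ for $|x|$ even. Hence $\phi(\St_sx)=\phi_1(\St_rx)$ is non-zero for some such $x$.
\end{proof}

\subsection{Powers of even-dimensional classes}
Let $n=|x|>0$, and use $x$ to replace $X$ by $K=K(\F,n)$. From now on $x$ is the fundamental class of $K$ and $\xi\in H_nK$ is its dual. We have
\[
\ell\geq4,\qquad m=\ell n\equiv0\pmod8,\qquad d=2m,\qquad h(\alpha)=\xi^{2\ell}.
\]
Put $Y=QK$ and $\HH=H^*Y$. Write $\Hbar$ for the augmentation ideal and $\HH_{\leq2}$ for the sum of weights $1$ and $2$. Let $x^{[i]}\in H^{in}\DD_iK$ be the bottom class, and put $y=x^{[\ell]}$. We derive a contradiction in four steps.

\smallskip
\emph{Step 1: an extension of $\HH$-modules.}
The loop map $\Omega S^{n+1}\to Y$ extending the bottom cell has image $\F[\xi]$ in homology. Let $I\subset\HH$ be its kernel in cohomology. Together with $\alpha$, it gives a map $W=\Omega S^{n+1}\vee S^d\to Y$. Since $h(\alpha)=\xi^{2\ell}$, the cohomology $E=H^*(Y,W)$ is an extension
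\[
0\to\F\{\omega\}\to E\to I\to0,\qquad|\omega|=d+1.
\]
It is an unstable module, an $\HH$-module, and a commutative algebra without unit. In degrees other than $d+1$, we identify elements of $I$ with their unique lifts.

We claim that
\begin{equation}\label{e:indec}
\omega\notin\Hbar E.
\end{equation}
By \cite{MM}, $\HH$ is free over the Hopf kernel $B$ of $\HH\to H^*\Omega S^{n+1}$, and $I=\HH\otimes_B\overline B$. By Borel's theorem, $B$ is a tensor product of monogenic algebras, with generators $b_i$. As an $\HH$-module, $I$ is thus presented on the $b_i$ by the relations $b_i\cdot b_j=b_j\cdot b_i$, together with a relation $b_i^{2^t-1}\cdot b_i=0$ for each truncated factor. Arbitrary lifts of the $b_i$ satisfy the first relations by commutativity. They satisfy the others because $d+1$ is odd. So the extension splits over $\HH$, which proves \eqref{e:indec}.

Let $\kappa$ be the stable class in $\Omega S^{n+1}$ given by the top cell of $(S^n)^{2\ell}$ in the standard stable splitting. Let $\theta$ be the stable class $\alpha+\kappa$ in $Y$. It factors through $W$ and is zero in the homology of $Y$. Hence $E$ is the restriction to $I$ of the extension defined by the cone of $\theta$.

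For $i<2\ell$, the restriction of $j_i$ to $(S^n)^{2\ell}$ is stably a sum of maps factoring through $i$ of the factors. It therefore kills $\kappa$, so $\theta$ and $\alpha$ have the same projection to $\DD_iK$. This has two consequences. First, by (e), the map $E\to I$ has an $\A$-linear section $\sigma$ over $I\cap\HH_{\leq2}$. Second, \eqref{e:eps} and \eqref{e:adem} give
\begin{equation}\label{e:omega}
\omega=Sq^4(Sq_3y)+Sq^m(Sq^1y)+Sq^{m-1}(Sq^2y)\qquad\text{in }E.
\end{equation}
The three classes in brackets lie in $I$, because $\A$ acts trivially on $H^*\Omega S^{n+1}$.

\smallskip
\emph{Step 2: the operations on $y$ modulo $\Hbar I$.}
The formal sum $\mathbf x=\sum_{i\geq0}x^{[i]}$ is group-like, since it is the ring map on $H_*Y$ that sends $\xi$ to $1$ and the other polynomial generators to $0$. Put
\[
e_i=Sq_i(\mathbf x)/\mathbf x^2,\qquad g_i=Sq^i(\mathbf x)/\mathbf x,\qquad
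\mathbf p=e_3+e_1e_2+e_1^3+Sq_1e_1 ,
\]
where the operations act on each homogeneous component. The series $\sum e_it^i$ and $\sum g_it^i$ are group-like. Hence $e_1$ and $g_1$ are primitive, and so is $\mathbf p$, by Newton's identity. The reduced coproduct of $g_2$ is $\overline\Delta g_2=g_1\otimes g_1$. All components of $e_1,e_3,g_1,g_2$ lie in $I$.

Name the following homogeneous components:
\[
\begin{array}{c|cccc}
\text{name}&p&G&a_i&b\\ \hline
\text{component of}&\mathbf p&e_1&g_1&g_2\\
\text{degree}&2m-3&m-1&in+1&m+2
\end{array}
\]
Modulo $\Hbar I$, we then have
\[
Sq_3y\equiv p+Sq_1G,\qquad Sq^1y\equiv a_\ell,\qquad Sq^2y\equiv b.
\]
The Adem relation for $Sq^4Sq^{m-2}$ and the instability of $E$ give $Sq^4Sq_1G=Sq^mSq^2G$ in $E$. Since $\Hbar E$ is an $\A$-submodule, \eqref{e:omega} becomes
\begin{equation}\label{e:omega2}
\omega\equiv Sq^4p+Sq^m(a_\ell+Sq^2G)+Sq^{m-1}b\pmod{\Hbar E}.
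\end{equation}

\smallskip
\emph{Step 3: the weights greater than two.}
By (b), $\Delta_j^*\mathbf x=1+\St_jx$. Put $\eta_i=Sq_ix/(1+x^2)$. For $j\geq2$, formula \eqref{e:St} gives
\[
\Delta_j^*e_1=c_0\St_j\eta_1,\qquad
\Delta_j^*e_2=c_1\St_j\eta_1+c_0^2\St_j\eta_2,\qquad
\Delta_j^*e_3=c_0^3\St_j\eta_3.
\]
Using $Sq_1c_0=c_0c_1$, we obtain
\[
\Delta_j^*\mathbf p=c_0^3\St_j\eta,\qquad\text{where }\ \eta=\eta_3+\eta_1\eta_2+\eta_1^3+Sq_1\eta_1 .
\]
As $n$ is even, the components of $\eta$ have degree $\equiv1\pmod4$. Also $Sq^1\eta_1=Sq^1\eta_3=0$ and $Sq^1\eta_2=\eta_1$, so $Sq^1\eta=\eta_1^2+\eta_1^2=0$. The primitives of weight $2^j$ form a copy of $c_0R_jM$ inside $I$. By Lemma \ref{l:c3}, $Sq^4$ kills in $E$ the part of $p$ of weight $2^j$, for every $j\geq2$. So in \eqref{e:omega2} we may replace $p$ by its part $p'\in\HH_{\leq2}$.

By \eqref{e:St} and \eqref{e:c}, the operation $Sq^2$ kills $\St_jx$ and $c_0\St_j\eta_1$ for $j\geq2$. Likewise $Sq^1$ kills $\St_jx$ for $j\geq1$. Primitives are detected by the $\Delta_j^*$, so the $a_i$ have weight one and $Sq^2G\in\HH_{\leq2}$. Since $\overline\Delta b$ has weight two, the parts of $b$ of higher weight are primitive, and they vanish for the same reason. Thus
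\begin{equation}\label{e:Xi}
\omega\equiv\sigma(\Xi)\pmod{\Hbar E},
\end{equation}
where $\Xi=Sq^4p'+Sq^m(a_\ell+Sq^2G)+Sq^{m-1}b\in I\cap\HH_{\leq2}$. Projecting \eqref{e:Xi} to $I$ shows that $\Xi$ is decomposable in $\HH$.

\smallskip
\emph{Step 4: the weights one and two.}
We have $\overline\Delta\Xi=Sq^{m-1}\sum_{0<i<\ell}a_i\otimes a_{\ell-i}$. Put $a=a_{\ell/2}$, which has odd degree $m/2+1$, and define
\[
\Xi'=Sq^{m-1}\Big(\sum_{0<i<\ell/2}a_ia_{\ell-i}\Big)+Sq^1\big(Sq_1a\cdot Sq_3a\big).
\]
The reduced coproduct of the last term is $\sum_{i+j=3}Sq_ia\otimes Sq_ja=Sq^{m-1}(a\otimes a)$. Hence $\Xi+\Xi'$ is a decomposable primitive of odd degree, and so is zero \cite{MM}.

The products appearing in $\Xi'$ lie in $\HH_{\leq2}\cap\Hbar I$ and have degree less than $d+1$. Since $\sigma$ is $\A$-linear, $\sigma(\Xi)=\sigma(\Xi')$ lies in $\Hbar E$. By \eqref{e:Xi}, so does $\omega$. This contradicts \eqref{e:indec} and proves Theorem \ref{thm:top}. \qed

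\appendix
\section{The Adams filtration of the second James--Hopf invariant}

\begin{lem}\label{l:AF}
If $X$ is connected and $\alpha\in\pi_d(QX)$ has Adams filtration at least $3$, then $j_2\alpha$ has Adams filtration at least $2$.
\end{lem}

\begin{proof}
Let $\Sigma^\infty\Omega^\infty Z\to TZ$ be the quadratic stage of the Goodwillie tower of a spectrum $Z$. There is a natural cofibre sequence $\DD_2Z\to TZ\to Z$. For $Z=\Sigma^\infty X$, the stable adjoint of $j_2$ factors through $TZ$ (see \cite{AK}).

Let $Z_3\to Z_2\to Z_1\to Z_0=\Sigma^\infty X$ be the Adams tower, and let $J$ be the fibre of the unit $S\to H\F$. For a spectrum $C$, call a class in $\pi_d(C\wedge TZ_i)$ \emph{good} if its image in $H_d(C\wedge Z_i)$ is zero. We claim that the image of a good class in $C\wedge TZ_{i-1}$ lifts to a good class in $J\wedge C\wedge TZ_{i-1}$.

Let $B_i$ be the fibre of $C\wedge TZ_i\to H\F\wedge C\wedge Z_i$. A good class lifts to $B_i$. There is a natural cofibre sequence
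\[
J\wedge C\wedge TZ_i\to B_i\to H\F\wedge C\wedge\DD_2Z_i ,
\]
and a natural map $B_i\to J\wedge C\wedge Z_i$ extending the projection. The map $Z_i\to Z_{i-1}$ is zero in homology, and so is its extended square. The image of the lift in $B_{i-1}$ therefore comes from $J\wedge C\wedge TZ_{i-1}$, and any preimage is good. This proves the claim.

A lift of $\alpha$ to $Z_3$ gives a good class in $TZ_2$. Two applications of the claim lift the image of $\alpha$ in $TZ_0$ to $J\wedge J\wedge TZ_0$, as required.
\end{proof}

\end{document}
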